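\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}\newcommand{\cY}{\mathcal Y}
\newcommand{\fY}{\mathfrak Y}\newcommand{\fa}{\mathfrak a}
\newcommand{\Q}{\mathbf Q}\newcommand{\Qb}{\overline{\mathbf Q}}\newcommand{\K}{\mathbf K}
\newcommand{\PP}{\mathbf P}\newcommand{\mult}{\operatorname{mult}}\newcommand{\Fr}{\operatorname{Fr}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\newcommand{\para}[1]{\par\medskip\noindent(#1)}

\begin{document}
\title{Calabi--Yau threefolds via heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Calabi--Yau threefold of Picard number one has only finitely many Fourier--Mukai partners. The difficulty is to bound the degrees of the partners, and we do this arithmetically. A derived equivalence changes the Faltings height by a bounded amount, and Calabi--Yau threefolds of Picard number one and bounded height have bounded degree, whatever their number fields of definition.
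\end{abstract}
\maketitle

\section*{\S1. Introduction}

The results of this paper are (1.5)--(1.10). The principal one is (1.5).

\para{1.1} A \emph{Calabi--Yau threefold} is a smooth projective threefold $Y$ with $K_Y\simeq\cO_Y$ and $H^1(\cO_Y)=0$. Suppose that $Y$ and a non-zero $3$-form $\eta$ are defined over a number field $\Bbbk$. For $\sigma:\Bbbk\to\mathbf C$ put $\|\eta\|_\sigma=|\int_{Y_\sigma}\eta\wedge\overline\eta|^{1/2}$.

Let $v$ be a finite place. An absolute value $w$ on $\overline{\Bbbk}_v(Y)$ extending $|\cdot|_v$ is \emph{divisorial} if its residue field has transcendence degree $3$. After a finite extension of $\Bbbk_v$, such a $w$ is given by the special fibre of a smooth, not necessarily proper, model of the function field [Ep]. We write $\|\eta\|_w$ for the absolute value of the ratio of $\eta$ to a generator of the relative $3$-forms on that model (cf.\ [Te]), and we put $\|\eta\|_v=\sup_w\|\eta\|_w$. A non-zero constant multiple of $\eta$ extends to a K\"ahler differential on a projective model, so this supremum is finite. For almost all $v$ it equals $1$ and is attained at the smooth reduction. The \emph{Faltings height}
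$$h(Y)=-\frac1{[\Bbbk:\Q]}\Big(\sum_v[\Bbbk_v:\Q_p]\log\|\eta\|_v+\sum_\sigma\log\|\eta\|_\sigma\Big)$$
depends neither on $\eta$ nor on $\Bbbk$.

We use the height to control Ricci-flat metrics. The passage from metrics to topology is the following special case of a recent theorem. All other results that we quote in the proofs are classical.

\begin{stmt}{Theorem (1.2) [NC, Theorem 1.8]}
Given $n$ and $D,v>0$, the compact connected Ricci-flat K\"ahler manifolds of dimension $n$, diameter at most $D$ and volume at least $v$ belong to finitely many deformation classes. In particular they have finitely many diffeomorphism types.
\end{stmt}

\para{1.3} A \emph{Fourier--Mukai partner} of a smooth projective variety $X$ is a smooth projective variety $Y$ with $D^b(Y)\simeq D^b(X)$. A K3 surface has finitely many partners [BM]. Oguiso [Og] showed that their number is unbounded, and he counted them when the Picard number is one. Kawamata [Ka] conjectured finiteness for every $X$. The set of partners is always countable [AT], and it is finite for manifolds of $K3^{[n]}$-type [Be]. It can be infinite for a blow-up of $\PP^3$ [Le].

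For K3 surfaces, one reads the degree of a partner of Picard number one from the discriminant of the transcendental lattice. For Calabi--Yau threefolds there is no such formula: $H^3$ is unimodular, and the Pfaffian--Grassmannian partners have degrees $14$ and $42$ [BC]. See [KRS] for the few other known pairs of Picard number one. Recent work bounds the Hodge numbers of Calabi--Yau threefolds [Xu], and the deformation types with a given cup form and second Chern class [Li]. It does not bound the cup form. So the question of [Og, (1.6)] takes the following form.

\begin{stmt}{Question (1.4)}
Does the derived category determine a Calabi--Yau threefold up to finitely many possibilities?
\end{stmt}

We answer it in Picard number one.

\begin{stmt}{Main Theorem (1.5)}
A complex Calabi--Yau threefold of Picard number one has only finitely many Fourier--Mukai partners up to isomorphism.
\end{stmt}

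Let $Y$ have Picard number one, and let $H$ be an ample generator of $\operatorname{Pic}Y$ modulo torsion. We call $d(Y)=H^3$ the \emph{degree} of $Y$. The Main Theorem comes from the next two statements.

\begin{stmt}{Theorem (1.6)}
For every real number $h_0$, the Calabi--Yau threefolds $Y$ over $\Qb$ of Picard number one with $h(Y)\le h_0$ have bounded degree. Hence they form a bounded family.
\end{stmt}

\begin{stmt}{Proposition (1.7)}
If $X$ and $Y$ are derived equivalent Calabi--Yau threefolds over $\Qb$, then $|h(X)-h(Y)|\le\log6$.
\end{stmt}

To prove (1.6) we normalize the polarization. Put
$$\delta=\lfloor d(Y)^{1/3}\rfloor,\qquad \omega=H/\delta,\qquad\text{so that }1\le\omega^3\le8 .$$
Let $0<\theta\le1$ be rational. We call $Y$ \emph{$\theta$-regular} if there are a birational morphism $Y'\to Y$ from a smooth projective threefold and an effective exceptional $\Q$-divisor $F$, possibly zero, with two properties. First, $K_{Y'/Y}\ge\theta F$. Second, for $0<a\le1$ the Seshadri constant of $\omega-aF$ is at least $\theta a$ at every point of $Y'$.

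\begin{stmt}{Proposition (1.8)}
Let $Y$ be $\theta$-regular and defined over $\Bbbk$. Let $D_\sigma$ be the diameter of the Ricci-flat metric of class $\omega$ on $Y_\sigma$. Then the average of the $D_\sigma$ is at most $C(\theta)\max(1,h(Y))$.
\end{stmt}

\begin{stmt}{Proposition (1.9)}
There are $\theta$ and $d_0$ such that every Calabi--Yau threefold over $\Qb$ of Picard number one and degree at least $d_0$ is $\theta$-regular.
\end{stmt}

The blow-up in (1.9) is needed because curves of very small $\omega$-degree cannot be excluded in advance. We treat them by a contraction criterion.

\begin{stmt}{Proposition (1.10)}
Let $\fY$ be a smooth formal threefold with trivial canonical bundle over an uncountable algebraically closed field of characteristic zero, whose reduced scheme is a connected projective curve. Assume that $H^1(\cO_\fY)=0$ and that $H^1(\Omega_\fY)$ and $H^1(T_\fY)$ are finite-dimensional. Then $\fY$ is the completion of a projective small resolution of an isolated singularity along its exceptional curve.
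\end{stmt}

The Picard number is used in an essential way in (1.9). We do not settle (1.4) for higher Picard numbers.

Several ideas have earlier sources. Proposition (1.8) is an analogue of the matrix lemma and the period theorem for abelian varieties, due to Masser, W\"ustholz and Bost; see [GR]. Xu [Xu] bounds normalized Seshadri constants outside a set of codimension two, and the point of (1.9) is to deal with that set. The Frobenius estimate for $\operatorname{ch}_3$ in (5.7) follows the pattern of [BMS], and (5.6) is a form of Reider's method. Lemma (5.8) plays a general point of a twisted self-product against the diagonal. We recall this device, for torsion line bundles, from OpenAI's series of preprints on uniform indices (see [OA]). The chains of thickenings in (4.5) go back to [CKM, Lecture 16], and counting curves after a general deformation is as in [BKL].

The letters $C,c$ denote positive absolute constants that may change from line to line. For $m$ divisible by $\delta$ we write $\cE(m)=\cE\otimes\cO(m\omega)$.

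\section*{\S2. Proof of (1.5), (1.6) and (1.7)}

In this section we assume (1.8) and (1.9).

\begin{stmt}{Lemma (2.1)}
Let $L\subset L'$ be a finite extension of function fields of dimension three over $\overline\Bbbk_v$. Let $w$ be divisorial on $L$, and let $w'$ run over its extensions to $L'$. For $3$-forms $\alpha$ of $L$ and $\beta$ of $L'$,
$$\|\alpha\|_{w'}\le\|\alpha\|_w,\qquad \|\operatorname{Tr}\beta\|_w\le\max_{w'}\|\beta\|_{w'} .$$
\end{stmt}

\begin{proof}
After a finite extension of $\Bbbk_v$, the valuation ring $A$ of $w$ and its integral closure $A'$ are both essentially smooth over the ring of integers. Pull-back maps $\Omega^3_A$ into $\Omega^3_{A'}$. The extension $A\subset A'$ is finite and flat with dualizing module $\Omega^3_{A'}\otimes(\Omega^3_A)^{-1}$. So the trace maps $\Omega^3_{A'}$ into $\Omega^3_A$.
\end{proof}

\para{2.2} \emph{Proof of (1.7).} The equivalence has a kernel $P$ [Or], and $\Gamma=6\operatorname{ch}_3(P)$ is represented by an integral cycle on $X\times Y$. The odd cohomology of a Calabi--Yau threefold is $H^3$. The Fourier--Mukai transform acts on it by $\operatorname{ch}_3(P)$ and preserves the Mukai pairing. Thus, for every $\sigma$, the map $\Gamma^*$ on $H^3$ is six times a Hodge isometry.

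Put $\eta_X=\Gamma^*\eta_Y$. Then $\|\eta_X\|_\sigma=6\|\eta_Y\|_\sigma$. The form $\eta_X$ is an integral combination of traces of pull-backs of $\eta_Y$, taken along the components of $\Gamma$ that dominate both factors. So $\|\eta_X\|_v\le\|\eta_Y\|_v$ by (2.1). Hence $h(Y)\le h(X)+\log6$, and we may exchange $X$ and $Y$. \qed

\para{2.3} \emph{Proof of (1.6).} Suppose $h(Y)\le h_0$ and $d(Y)\ge d_0$. By (1.8) and (1.9), some conjugate $Y_\sigma$ has a Ricci-flat metric of volume at least $1/6$ and of diameter bounded in terms of $h_0$. By (1.2) there are finitely many possibilities for the cohomology ring of $Y_\sigma$. This ring determines $d(Y_\sigma)=d(Y)$. The last assertion of (1.6) follows from [KM]. \qed

\begin{stmt}{Lemma (2.4)}
Let $\mathcal X\to S$ be a family of Calabi--Yau threefolds over an integral $\Qb$-variety. Then $h(\mathcal X_s)$ is bounded above on some Zariski dense subset of $S(\Qb)$.
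\end{stmt}

\begin{proof}
Shrink $S$ so that it is affine, there is a relative volume form $\eta$, and a fibrewise dense open set of $\mathcal X$ is finite over $\mathbf A^3_S$. Choose a regular function $\varphi$ on this open set with
$$\operatorname{Tr}(\varphi\eta)=P\,dx_1\wedge dx_2\wedge dx_3,\qquad 0\ne P\in\cO(S)[x].$$
Shrinking again, we may assume that this identity specializes and that $P_s\ne0$ for all $s$. The function $\varphi$ satisfies a monic equation over $\cO(S)[x]$. Let $b_j\in\cO(S)$ be the finitely many coefficients of that equation.

At every place $v$, each coefficient of $P_s$ has absolute value at most
$$C_v\max_j(1,|b_j(s)|_v)\,\|\eta_s\|_v .$$
At a finite place this holds with $C_v=1$, by (2.1) for the Gauss norm. At an infinite place it holds with $C_v$ independent of $s$, by integration over the unit polydisc. The product formula now bounds $h(\mathcal X_s)$ by the Weil height of $(b_j(s))_j$ plus a constant. Points of bounded Weil height are Zariski dense: take the preimages of tuples of roots of unity under a finite map to affine space.
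\end{proof}

\para{2.5} \emph{Proof of (1.5).} A partner $Y$ of $X$ has trivial canonical bundle. It has $H^1(\cO_Y)=0$ by invariance of $HH^1$, and $b_2(Y)=1$ by invariance of the even cohomology.

Spread $X$ out to a family $\mathcal X\to S$ over $\Qb$, and let $h_0$ be a bound given by (2.4). Spread $Y$ and the equivalence out over a $\Qb$-variety dominating $S$. Specializing, we find a Calabi--Yau threefold over $\Qb$, of Picard number one and degree $d(Y)$, which is a partner of some $\mathcal X_s$ with $h(\mathcal X_s)\le h_0$. By (1.7) and (1.6), $d(Y)$ is bounded in terms of $X$.

So all partners occur in one smooth projective family $\cY\to T$ of finite type. Consider the points $t\in T$ that admit a morphism of Hodge structures $H^3(\cY_t,\mathbf Z)\to H^3(X,\mathbf Z)$ multiplying the intersection form by $36$. By (2.2) they include all partners. These morphisms are integral Hodge classes of fixed self-intersection, so by [CDK] the points form an algebraic set. On each of its finitely many connected components the period map is constant. By the local Torelli theorem, the fibres over one component are isomorphic. \qed

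\section*{\S3. Proof of (1.8)}

\para{3.1} For $k\ge1$ put $N=\binom{k+3}3$ and $M=kN/4$. The determinant of the bundle of $k$-jets of $\cO(m)$ is $\cO(mN)\otimes K_Y^M$. So sections $s_1,\dots,s_N$ of $\cO(m)$ have a Wronskian
$$W=\det\Big(\frac{\partial^\alpha s_i}{\alpha!}\Big)_{|\alpha|\le k,\ i}\Big(\frac{dz_1\wedge dz_2\wedge dz_3}{\eta}\Big)^M\in H^0(\cO(mN)).$$
Divided derivatives are integral on a smooth model. Hence, for divisorial $w$,
\begin{equation}\tag{3.1.1}
\|W\|_w\le\|\eta\|_w^{-M}\prod\|s_i\|_w .
\end{equation}

We need an archimedean version that does not involve bounds on the curvature. Fix $\sigma$ and drop it from the notation. Let $\omega$ also denote the Ricci-flat form, give $\cO(m)$ a metric of curvature $m\omega$, and put $\Delta u=\frac i{2\pi}\partial\overline\partial u\wedge\omega^2/\omega^3$.

Let $\psi$ be a continuous function with $\Delta\psi\le C$ as a distribution. Put $|s|_\psi^2=|s|^2e^{-m\psi}$, and let $\langle\ ,\ \rangle_\psi$ be the corresponding $L^2$ product. Then $\Delta\log|s|^2_\psi\ge-m'$, where $m'=(1+C)m$. By the mean value inequality on balls of radius $m^{-1/2}$, the Bergman function $B_\psi$ of $\langle\ ,\ \rangle_\psi$ is at most $Cm^3$ once $m$ is large in terms of $Y$.

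\begin{stmt}{Lemma (3.2)}
Let $k\le m$ and let $s_1,\dots,s_N$ be orthonormal for $\langle\ ,\ \rangle_\psi$. If $m$ is large, then at every point
$$\log\big(|W|_\psi\,\|\eta\|^M\big)\le CN\big(k\log(em/k)+\log m\big).$$
\end{stmt}

\begin{proof}
We may assume $W\ne0$. Let $V$ be the span of the $s_i$. At a point where $W$ does not vanish, take coordinates that are unitary there. Let $\cK_j\subset V$ consist of the sections vanishing to order greater than $j$. Taking the leading term defines an isomorphism $A_j$ from $\cK_{j-1}\cap\cK_j^\perp$ onto the space of forms of degree $j$, which has dimension $r_j=\binom{j+2}2$. Make the monomials orthogonal with $\|z^\alpha\|^2=\alpha!$, and put
$$a_j=\frac2{r_j}\log|\det A_j|,\qquad N_j=\sum_{i\le j}r_i,\qquad u_j=\frac1{N_j}\sum_{i\le j}r_ia_i .$$

Up to a constant, $N_ju_j$ is the logarithm of the squared norm of the top exterior power of the $j$-jet map of $V$. The canonical bundle is flat. So the curvature formula for the subbundle $\cK_j$ gives $m'+\Delta u_j\ge0$ and, for $j<k$,
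$$N_j(m'+\Delta u_j)\ge c\sum_{l=1}^3\|A_j^{-1}\partial_lA_{j+1}\|^2_{HS}.$$
The operator $\sum\partial_l^*\partial_l$ on forms of degree $j+1$ is the scalar $j+1$. The operator $\sum\partial_l\partial_l^*$ on forms of degree $j$ is also scalar. Diagonalize $A_jA_j^*$ and $A_{j+1}A_{j+1}^*$, and apply the weighted inequality of arithmetic and geometric means. It shows that the last sum is at least $(j+1)r_{j+1}e^{a_{j+1}-a_j}$. Since $(j+1)r_{j+1}=3N_j$, we get
$$e^{a_{j+1}-a_j}\le C_1(m'+\Delta u_j).$$
Put $\tilde a_j=a_j-j\log(C_1m')$, and let $\tilde u_j$ be the corresponding weighted averages. Then
\begin{equation}\tag{3.2.1}
\tilde a_{j+1}-\tilde a_j\le\Delta\tilde u_j/m'.
\end{equation}

Let $U=\max_{j\le k}\sup_Y\tilde u_j=\tilde u_{j_0}(x)$. Let $\chi$ be the heat kernel of $\Delta$ at $x$, at time $t=6k/m'$. The Li--Yau inequality [LY] says that $\Delta\chi\ge-3\chi/t$. Put
$$y_j=\int(U-\tilde a_j)\chi,\qquad \overline y_j=\int(U-\tilde u_j)\chi\ge0 .$$
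Then $\overline y_j$ is a weighted average of $y_0,\dots,y_j$, and (3.2.1) gives $y_{j+1}\ge y_j-\overline y_j/2k$. It follows that $y_j\ge\frac12\max_{i\le j}y_i\ge\frac12y_0$. On the other hand, $\Delta\tilde u_{j_0}\ge-m'$ gives $\overline y_{j_0}\le m't=6k$. So $y_0\le12k$.

Since $a_0\le\log B_\psi$, we obtain $U\le12k+\log(Cm^3)$. The pointwise norm of $\eta$ is constant and comparable to $\|\eta\|$. Therefore
$$2\log(|W|_\psi\|\eta\|^M)\le NU+CM+\sum_{|\alpha|\le k}\log\frac{(C_1m')^{|\alpha|}}{\alpha!}.$$
We conclude by $\alpha!\ge(|\alpha|/3e)^{|\alpha|}$.
\end{proof}

\begin{stmt}{Lemma (3.3)}
Fix a rational number $0<\epsilon\le1$. For $m$ large, $k=\epsilon m$ and arbitrary $s_i$,
$$\log\frac{\|W\|_{\sup}\|\eta\|^M}{\prod\|s_i\|_{\sup}}\le mN\Big(C\epsilon\log\frac e\epsilon-\frac14(c\epsilon^3D-1)_+\Big).$$
\end{stmt}

\begin{proof}
Fix $x$, and let $r$ be the distance from $x$. Put $R=(c\epsilon^3D-1)_+$ and $\psi=\min(\sqrt{1+r^2}-1,R)$. By Laplacian comparison, $\Delta\psi\le C$.

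For $0\le\lambda\le1$, let $f(\lambda)$ be the logarithm of the determinant of $e^{m\lambda R}\langle\ ,\ \rangle_{\lambda\psi}$ relative to $\langle\ ,\ \rangle_0$ on $H^0(\cO(m))$. Then
$$f'(\lambda)=m\int(R-\psi)B_{\lambda\psi}\le Cm^4R\operatorname{vol}B(x,R+1)\le Cm^4R(R+1)/D .$$
The last step is the Bishop--Gromov inequality for annuli around a point farthest from $x$. If the constant $c$ in $R$ is small, we get $f(1)\le mNR/2$.

All the relative eigenvalues at $\lambda=1$ are at least one. So the Gram determinant of the $s_i$ for $\langle\ ,\ \rangle_\psi$ is at most $e^{-mNR/2}$ times that for $\langle\ ,\ \rangle_0$. Now apply (3.2) at $x$, where $\psi=0$, and Hadamard's inequality.
\end{proof}

\para{3.4} Enlarge $\Bbbk$ so that $H$, $Y'$ and $F$ are defined over it. For each finite $v$ choose a divisorial $w_v$, equal to the smooth reduction for almost all $v$. Choose them so that replacing $\|\eta\|_v$ by $\|\eta\|_{w_v}$ raises the height by at most $1$. Norm the sections of $\cO(m)$ by $w_v$, using a fixed rational section of $H$, and by the supremum at infinite places.

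For $0\ne s\in R_m=H^0(\cO(m))$, define $\widehat{\deg}\,s$ by the formula for $h(Y)$ with $s$ in place of $\eta$. Let $R_m^t$ be the $\Bbbk$-span of the sections with $\widehat{\deg}\,s\ge tm$. Then $R^t_mR^t_n\subset R^t_{m+n}$. Let $h^+=\max(1,h(Y))$, and let $\overline D$ be the average diameter. By (3.1.1), (3.3) and multilinearity, Wronskians of order $k=\epsilon m$ of elements of $R^t_m$ lie in $R_{mN}^{t+\gamma(\epsilon)}$ for large $m$, where
$$\gamma(\epsilon)=\tfrac14(c\epsilon^3\overline D-1)_+-C\epsilon\big(h^++\log(e/\epsilon)\big).$$

For an exceptional $\Q$-divisor $G$ on $Y'$, let $\mu(G)$ be the supremum of the $t$ for which some $R_m^t\cap H^0(m(\omega-G))$ is base point free on $Y'$. A section ring is finite over the subring generated by a free system. Hence, if $t<\mu(G)$, then
\begin{equation}\tag{3.4.1}
H^0(m(\omega-G))\subset R^t_m\quad\text{for all large and divisible }m .
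\end{equation}

The number $\mu(0)$ is finite. Indeed, the $w_v$-norm on $R_m$ dominates the supremum norm of a fixed model up to a factor $e^{O(m)}$. To see this, take a normal projective model on which $w_v$ appears; its special fibre is connected, so the orders of a section along the components differ by $O(m)$. The product formula at one algebraic point then bounds $\mu(0)$. By (3.4.1), $\mu(F)\ge\mu(0)$.

Let $0<a\le1$ be rational and $\epsilon=\theta a/2$. For large divisible $m$, the bundle $m(\omega-aF)$ generates $\epsilon m$-jets at every point of $Y'$. So its Wronskians form a free system in $mN(\omega-G)$, where
$$G=aF-\tfrac\epsilon4K_{Y'/Y}\le a'F,\qquad a'=(1-\theta^2/8)a .$$
Applying (3.4.1) twice, we obtain $\mu(a'F)\ge\mu(aF)+\gamma(\theta a/2)$. Start from $a_0=1$ and iterate. The numbers $a_j$ decrease geometrically, so the losses are summable:
\begin{equation}\tag{3.4.2}
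\liminf_j\mu(a_jF)\ge\mu(0)+c\theta^3\overline D-C(\theta)h^+ .
\end{equation}

Finally, fix $\epsilon>0$ smaller than the Seshadri constants of $\omega$ on $Y$ itself. The codimension of $H^0(m(\omega-aF))$ in $R_m$ is at most $\beta(a)N$ for large divisible $m$, where $\beta(a)\to0$ as $a\to0$. So at any point of $Y$ we can generate the $\epsilon m$-jets by $N$ sections, all but $\beta(a)N$ of which lie in this subspace. Their Wronskians give
$$\mu(0)\ge(1-\beta(a))\mu(aF)+\beta(a)\mu(0)+\gamma(\epsilon).$$
Let $a\to0$ and then $\epsilon\to0$. We find $\limsup_j\mu(a_jF)\le\mu(0)$. Together with (3.4.2), this proves (1.8). \qed

\section*{\S4. Proof of (1.10)}

Let $\K$ be the ground field, $\Sigma$ the reduced curve and $\fa$ its ideal. A \emph{thickening} is a closed subscheme of some $V(\fa^n)$. The functor $H^1$ is right exact here, so every thickening has $H^1(\cO)=0$. In particular the components of $\Sigma$ are smooth rational curves. The hypotheses of (1.10) pass to the completion along any component.

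Call $\fY$ \emph{contractible} if some global functions $g_1,\dots,g_n$ generate an ideal of definition. It suffices to prove this. Indeed, $\fY$ is then proper over $\operatorname{Spf}\K[[g]]$. By Grothendieck's existence theorem it is the completion of a regular scheme projective over $R=H^0(\cO_\fY)$. A curve in the fibre over a non-closed point would put that point in the support of $H^1(\Omega)$, which has finite length. So we have a small resolution of $\operatorname{Spec}R$. We recall that $R$ is then a hypersurface double point [Re].

\begin{stmt}{Lemma (4.1)}
Let $Q$ be a coherent sheaf on $\fY$ that has no quotient $\cO_\Gamma(a)$ with $a<0$, for any component $\Gamma$ of $\Sigma$. Then $Q$ is globally generated.
\end{stmt}

\begin{proof}
First let $Q$ be a sheaf on $\Sigma$, and use induction on the number of components. Let $\Sigma'$ be the union of the components other than $\Gamma$. Then $I_\Gamma Q$ is a quotient of $I_\Gamma\otimes Q|_{\Sigma'}$, hence of a sum of copies of $I_\Gamma\subset\cO_\Sigma$. As $H^1(I_\Gamma)=0$, the sections of $Q|_\Gamma$ lift.

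Next let $\fa^nQ=0$, and use induction on $n$. The sheaf $\fa Q$ is a quotient of $\fa\otimes(Q/\fa^{n-1}Q)$, and $H^1(\fa)=0$. So the sections of $Q|_\Sigma$ lift. The general case follows by the Mittag-Leffler condition.
\end{proof}

In particular, suppose that $Z\subsetneq Z'$ are thickenings with $h^0(\cO)=1$. Then $I_Z/I_{Z'}$ has no cohomology, so it has a quotient $\cO_\Gamma(-1)$.

\para{4.2} Let $\cY$ be a formal deformation of $\fY$ over a complete local domain $A$. A \emph{generic curve} is an irreducible curve in the geometric generic fibre of a closed subscheme of $\cY$ that is proper over $A$. Let $\Gamma$ be a union of $n$ distinct generic curves. By semicontinuity, $H^1(\cO_\Gamma)=0$ and $h^1(\Omega|_\Gamma)\le h^1(\Omega_\fY)$. The sheaf $\Omega|_\Gamma$ maps with finite cokernel to the sum of the canonical bundles of the components. Hence
\begin{equation}\tag{4.2.1}
n\le h^1(\Omega_\fY).
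\end{equation}

Cover $\Sigma$ by two affine open sets. Reglue them by $\exp(\sum s_i\xi_i)$, where the $\xi_i$ represent a basis of $H^1(T_\fY)$. We call the result the \emph{full deformation}. Its base is $B=\K[[s]]$.

\begin{stmt}{Lemma (4.3)}
The generic curves of the full deformation are pairwise disjoint and have normal bundle $\cO(-1)^2$.
\end{stmt}

\begin{proof}
Let $\Gamma$ be one generic curve, or the union of two that meet. As $H^1(\cO_\Gamma)=0$, it is a line or a pair of lines meeting in a node. So it is abstractly defined over $\K$, and every derivation of $B$ lifts to $\Gamma$. Thus the Kodaira--Spencer classes vanish in $H^1(T|_\Gamma)$. They span this group by Nakayama's lemma, so $H^1(T|_\Gamma)=0$.

For one curve this gives the normal bundle. For two curves meeting at $p$, the quotient of $T|_\Gamma$ by $T_{\Gamma_1}(-p)\oplus T_{\Gamma_2}(-p)$ has Euler characteristic $3-4<0$, a contradiction.
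\end{proof}

\begin{stmt}{Lemma (4.4)}
Let $Z$ be a thickening with $h^0(\cO_Z)=1$. Suppose that, over every extension of $\K$, it is the only such thickening with its cycle. Then $Z$ extends to a flat family in any deformation over $B$, after a finite extension of $B$.
\end{stmt}

\begin{proof}
The scheme $Z$ is Cohen--Macaulay of codimension two, so its obstructions lie in $H^1(N_Z)$. The sheaves $\mathcal Ext^i(\cO_Z,\cO_Z)$ are $\cO_Z$, $N_Z$ and the dualizing sheaf of $Z$. By duality $\chi(\cO_Z,\cO_Z)=0$, and so $\chi(N_Z)=0$. Hence the ring of embedded deformations of $Z$ over $B$ has dimension at least $\dim B$.

It remains to see that this ring is finite over $B$. If not, $Z$ moves in $\fY$ in a non-constant family over $\K[[t]]$. By the uniqueness of $Z$, the generic member has a component outside $\Sigma$. The substitutions $t\mapsto t^j$ multiply the $t$-adic order of $\fa$ on that component by $j$. So they produce infinitely many generic curves in the trivial deformation, contrary to (4.2.1).
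\end{proof}

\begin{stmt}{Lemma (4.5)}
If $\Sigma$ is irreducible, then $\fY$ is contractible.
\end{stmt}

\begin{proof}
Suppose not. A \emph{chain} of length $k$ is a sequence of ideals $\fa=J_1\supset\dots\supset J_k$ such that $J_j/J_{j+1}\simeq\cO_\Sigma(-1)$ and $Z_k=V(J_k)$ lies generically on a smooth surface. Let $V_k$ be $J_k/\fa J_k$ modulo torsion, a bundle of rank two. It has no quotient of degree at most $-2$, because $\chi(\cO_{Z_k})=1$ and $H^1(\cO)=0$. It has a quotient $\cO(-1)$, because otherwise $J_k$ would be globally generated. So $V_1=\cO(-1)\oplus\cO(3)$, and this defines $J_2$.

For $k\ge2$, the map to $\fa/\fa^2$ gives an exact sequence
$$0\to\cO(d_k)\to V_k\to\cO(e_k)\to0,\qquad (d_2,e_2)=(-2,3).$$
If $e_k\ge0$, the map to $\cO(-1)$ is non-zero on $\cO(d_k)$. Then $d_k\le-1$, and the kernel prolongs the chain with $e_{k+1}=e_k+d_k+1$.

\smallskip
\emph{Step 1: local description.} At $p\in\Sigma$ take coordinates $t,x,y$ with $\fa=(x,y)$ and $J_2=(x,y^2)$. Let $f\in J_k$ lift a generator of $\cO(e_k)$, and let $g\in J_k\cap\fa^2$ lift a generator of $\cO(d_k)$. Then $Z_k$ is the Weil divisor $k\Sigma$ on the surface $f=0$. Expand the functions on this surface in $\K((t))[[y]]$. Let $\pi_k(p)$ be the largest pole order of the coefficient of $y^k$, among regular functions that vanish to order $k$ along $\Sigma$. Then
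$$d_k=-k+\sum_p\pi_k(p).$$

If $d_k=-1$, the next $f$ has the form $f+ug$. If $d_k=-2$, the same holds except at one point, the \emph{break}, where the next $f$ is $tf-ug$ with $u$ a unit. At a point with no break so far, $\pi_k=0$. At a point with a single break, at step $j<k$, we can choose coordinates with $f=tx-y^j$. There $\pi_k=\lfloor k/j\rfloor$ and $g$ is a monomial in $x,y$.

At other points we use weights $1,w,w'$ for $t,y,x$. Suppose that the initial form of $f$ defines a curve $E\subset\PP(1,w,w')$ that is smooth at $P=(1:0:0)$, with local parameter $y$. Let $n$ be the least degree of a non-zero form on $E$ that vanishes on $kP$. Suppose that some such form has order exactly $k$, and that the forms of each higher degree map onto $\cO_{kP}$. Lifting the form weight by weight, we get
\begin{equation}\tag{4.5.1}
\pi_k(p)=kw-n .
\end{equation}

\emph{Step 2: the first breaks.} Step $k=2$ has a break $p_1$. Then $(d_3,e_3)=(-2,2)$, so step $3$ has a break $p_2$, and $e_4=1$.

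If $p_2\ne p_1$, then $d_4=-1$ and $d_5=-2$. So step $5$ has a break $p_3$, and $e_6=0$. If $p_3$ were a new point, we would have $d_6=-6+3+2+1=0$, which is impossible.

If $p_2=p_1$, then $f=t^2x-ty^2-uxy$ there. For the weights $(1,2,3)$, the curve $E$ is $x=y^2/(1-uy)$. The forms of degree $5$ restrict to the functions $q(y)/(1-uy)$ with $\deg q\le3$. Those of degree $6$ restrict to the functions $q(y)/(1-uy)^2$ with $\deg q\le5$. By (4.5.1), $\pi_4=2$, with $g=x^2$. So step $4$ has a break $p_3$, and $e_5=0$. If $p_3$ were new, we would have $\pi_5(p_1)=4$ and $d_5=-5+4+1=0$, which is impossible.

Thus we reach a chain with $e_k=0$ and one of the following equations at $p=p_3$:
$$\begin{array}{c|c|c|c}
k&(1,w,w')&f&a\\\hline
5&(1,2,3)&t^3x-t^2y^2-utxy-u'x^2&1\\
6&(1,1,2)&t^2x-ty^3-uxy^2&2\\
6&(1,1,1)&t^2x-ty^2-ux^2y&3
\end{array}$$
In each case $f$ has weight $n_0=1+w+w'$ and $f\equiv t^{n_0-w'}x$ modulo $\fa^2$. If $a>1$, there is exactly one other point with a break, and there $f=tx-y^a$. If $a=1$, there is none.

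\smallskip
\emph{Step 3: prolonging the chain.} Suppose we have a chain, at least as long as in the table, with the properties just listed. Let $\varphi\in\fa^2$ be a weighted form of degree $n_0$. On a punctured affine neighbourhood of $p$ there is an automorphism that fixes $t,y$ and sends $f$ to $f+\varphi$. Reglue $\fY$ by it. By semicontinuity, for very general $\varphi$ the new formal scheme satisfies the hypotheses of (1.10), and $h^1(\Omega)$ has not increased. It contains a thickening equal to $Z_k$ away from $p$, and equal to $k\Sigma$ on $f+\varphi=0$ near $p$.

Now $E$ is a smooth elliptic curve, $\cO_E(1)$ has degree $a$, and $\cO_E(1)(-aP)$ is not torsion. By (4.5.1),
$$\pi_j(p)=jw-\lceil(j+1)/a\rceil\qquad(j\ge1).$$
Adding $\lfloor j/a\rfloor$ for the other point when $a>1$, we get $j-1$ in all three cases. So we again have a chain of length $k$. No non-zero form of degree less than $n_0$ vanishes on $kP$, because $a(n_0-1)\le k$. Hence $e_k=0$, $d_k=-1$, and $g$ has weight at least $n_0$. So $V_k=\cO(-1)\oplus\cO$, and the chain prolongs without a break to one with the same properties.

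\smallskip
\emph{Step 4: counting.} Repeating Step 3, we obtain a chain of length $k>h^1(\Omega)$ with $e_k=0$. For $j<k$ we have $V_j=\cO(-1)\oplus\cO(e_{j+1})$ with $e_{j+1}\ge0$, so the quotient $\cO(-1)$ is unique. By the remark after (4.1), $Z_j$ is the only thickening of multiplicity $j\le k$ with $h^0=1$.

By (4.4), each $Z_j$ extends to the full deformation. Its generic member has $h^0=1$. By (4.3) it is supported on one curve with conormal bundle $\cO(1)^2$, and by the same remark it is reduced. We have found $k$ generic curves of different degrees, contrary to (4.2.1).
\end{proof}

\para{4.6} Now let $\Sigma$ be reducible. We first check that a component $\Gamma$ can be flopped, simultaneously in a given deformation $\cY$ over $B$.

By (4.5), the completion along $\Gamma$ contracts to a double point $\operatorname{Spec}R$. Let $\Sigma'$ be the rest of $\Sigma$, and let $\mathfrak p\subset R$ be the ideal of its image. There is an ideal of definition $\mathfrak c\subset\cO_\fY$ that equals $\mathfrak p\cO$ in the completion along $\Gamma$ and equals $I_{\Sigma'}$ away from $\Gamma$. Take a line bundle $L$ of degree zero on $\Gamma$ and of large degree on the other components. By (4.1), $L$ and $\mathfrak c\otimes L$ are globally generated.

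Two general sections of $L$ give a map $t:\fY\to\PP^1$, with $t(\Gamma)=0$, say. On $t^{-1}(\mathbf A^1)$ the ideal $\mathfrak c$ is generated by functions $g_i$. These functions lift to $\cY$, since $H^1(\cO)=0$. They make this open subset of $\cY$ proper over $\operatorname{Spf}\K[t][[s,g]]$. We algebraize it and take the Stein factorization. This is a small contraction, and $\Gamma$ is its only positive-dimensional fibre over a closed point.

The complete local ring at the image of $\Gamma$ is a double point over $B$. Its involution acts as $-1$ on the class group. As in [Ko], the flop therefore exists, and over the complete local ring it is the original morphism composed with the involution. We complete and glue back to obtain $\cY^+$ and its special fibre $\fY^+$.

The sheaves $\cO$, $\Omega$ and $T$ have the same direct images from $\fY$ and from $\fY^+$. Their $R^1$ have finite length, and $R^1\cO=0$. So $\fY^+$ again satisfies the hypotheses of (1.10).

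\para{4.7} Take the full deformation $\cY$, and a line bundle $D$ on it with negative degree on each component of $\Sigma$. As long as some component has negative $D$-degree, flop it.

By (4.2.1) and (4.3), the generic curves are finite in number and disjoint. A flop replaces some of those of negative degree by curves of positive degree, one for one. It does not touch the others, so the curves stay disjoint. By (4.4) applied to the flopped component, at least one curve is replaced. Hence the process stops.

On the last model $D$ is globally generated, by (4.1). Flops preserve sections and are isomorphisms outside the flopped curves. So the base ideal of $D$ on $\fY$ is an ideal of definition. Multiplying the sections of $D$ by those of the globally generated bundle $D^{-1}$, we see that $\fY$ is contractible. \qed

\section*{\S5. Proof of (1.9)}

Until (5.9), $Y$ is a complex Calabi--Yau threefold of Picard number one, and $\delta$ is larger than a suitable absolute constant. The \emph{degree} of a curve $\Gamma$ is $\omega\cdot\Gamma$. Every surface in $Y$ is numerically $b\omega$ with $b\ge\delta$. The bundle $\Omega=\Omega_Y$ is polystable by Yau's theorem. It is stable, since a parallel splitting would give $b_2\ge2$.

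\para{5.1} If $\cE\subset S^j\Omega$ has rank $r$, then
\begin{equation}\tag{5.1.1}
h^0(\cE(m))\le r\big(m^3\omega^3/6+O(m^2)\big),
\end{equation}
with an implied constant depending only on $Y$. To see this, restrict twice to general members of a fixed very ample system, so that $\Omega$ is semistable on the resulting curve. On that curve use $h^0\le r(\mu_{\max}+1)$, and $h^0=0$ if $\mu_{\max}<0$.

Filter the trivial bundle $H^0(\cO(m))\otimes\cO_Y$ by the order of vanishing at the variable point. The graded pieces are sheaves $\cG_j(m)$, where $\cG_j\subset S^j\Omega$ consists of the leading forms. Clearly $\sum c_1(\cG_j(m))=0$.

\begin{stmt}{Lemma (5.2)}
Let $Z$ be $Y$, or $Y\times Y$ polarized by $\omega_1+\omega_2$. Let $\cG_\alpha\subset S^{j_\alpha}\Omega_Z$ be subsheaves of total rank $N$ with $\sum c_1(\cG_\alpha(m))=0$. In the second case assume that they are generically invariant under the exchange of the factors. Suppose that, at a very general point, $\partial_v^{n+1}$ kills every $\cG_\alpha$ for some tangent vector $v\ne0$. Then the mean $\overline\jmath=N^{-1}\sum j_\alpha\operatorname{rk}\cG_\alpha$ is at most $6n+Cm/\delta$.
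\end{stmt}

\begin{proof}
Assume $\overline\jmath>6n$. The generic fibre of $\mathcal D=\bigotimes\det\cG_\alpha$ is a line in a representation of $SL(\Omega_Z)$. Give weight $1$ to the covectors that kill $v$, and weight $1-\dim Z$ to a complementary one. Every monomial occurring in $\cG_\alpha$ has weight at least $j_\alpha-6n$. So the line is unstable, and its optimal normalized weight $\kappa$ is at least $cN(\overline\jmath-6n)$.

Kempf's optimal flag [Ke] is defined over the function field. It gives proper saturated subsheaves $\cE_i\subset\Omega_Z$ and decreasing weights $\lambda_i$, which we scale to have norm one. The construction of Ramanan and Ramanathan [RR, \S1] gives
$$\deg\mathcal D\le\kappa\sum(\lambda_i-\lambda_{i+1})\deg\cE_i .$$
Each $\cE_i$ has negative degree. For $Y\times Y$, the only other possibilities are the cotangent bundles of the two factors. They cannot occur, because the flag is unique and so invariant under the exchange. By integrality, $\deg\cE_i\le-c\delta$. Since $\deg\mathcal D\ge-CmN$, we get $\kappa\le CmN/\delta$.
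\end{proof}

\para{5.3} We use the differentiation lemma of [EKL] in the following form [Na]. Let $M$ be nef and big, let $x$ be very general, and let $\Gamma$ be a curve with $M\cdot\Gamma<\epsilon\mult_x\Gamma$. Then
\begin{equation}\tag{5.3.1}
\mult_\Gamma D\ge\mult_xD-j\epsilon\qquad\text{for all }D\in|jM| .
\end{equation}
Note also the following. If $D$ has multiplicity at least $\mult_xD-n$ along a closed set whose tangent cone at $x$ contains $v$, then $\partial_v^{n+1}$ kills the leading form of $D$ at $x$.

For the sheaves $\cG_j$ of (5.1) we have $\overline\jmath\ge cm$, since $N\ge cm^3$. So (5.2) and (5.3.1) show that \emph{the Seshadri constant of $\omega$ at a very general point is at least $c$}. Consequently, a divisor of class $b\omega$ has multiplicity at most $Cb$ there. Likewise, a divisor of class $b_1\omega_1+b_2\omega_2$ on $Y\times Y$ has multiplicity at most $C(b_1+b_2)$ at a very general point and along the diagonal.

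\begin{stmt}{Lemma (5.4)}
There is an absolute constant $t_0$ with the following property. Call a curve \emph{bad} if the $\Q$-twist $\Omega\langle t_0\omega\rangle$ is not nef on it. Then there are $k$, $r$, $m\le Ck$ and a non-zero section $s$ of $(\bigwedge^rS^k\Omega)(mr)$ that has multiplicity at least $ckr$ along every bad curve. The bad curves are finite in number.
\end{stmt}

\begin{proof}
Take the filtration of (5.1) for a large $m_1$, and let $r_j=\operatorname{rk}\cG_j$. By (5.3), $\cG_j$ has full rank for $j\le cm_1$. The graded pieces of $H^0(\cO(m_1))\otimes H^0(\cO(m_2))$ generate subsheaves of $\cG_j(m_1+m_2)$, of ranks $r'_j$ say. By (5.1.1),
$$\sum(r_j-r'_j)\le C\frac{m_1}{m_2}\sum r_j .$$
Take $m_2/m_1$ to be a large constant, and put $m=m_1+m_2$. For some $k\in[cm_1/2,cm_1]$ we find $r\ge\frac{999}{1000}\operatorname{rk}S^k\Omega$ generically independent sections of $S^k\Omega(m)$. Let $s$ be their exterior product, and choose $t_0\ge4m/k$.

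Let $\Gamma$ be bad, and let $-\Lambda<-t_0\,\omega\cdot\Gamma$ be the minimal slope of $\Omega$ on its normalization. The maximal slope is at most $2\Lambda$. There is a curve $\Gamma'\subset\PP(\Omega)$ over $\Gamma$ on which $\cO_{\PP}(1)$ has degree between $-\Lambda$ and $-\Lambda/2$. Here degrees on $\Gamma'$ are divided by $[\Gamma':\Gamma]$. On the normalization of $\Gamma'$, the cotangent bundle of $\PP(\Omega)$ has slopes at most $3\Lambda$.

Suppose that a section of $S^k\Omega(m)$, viewed on $\PP(\Omega)$, has multiplicity $\mu$ along $\Gamma'$. Its leading form shows that $3\Lambda\mu-k\Lambda/2+m\,\omega\cdot\Gamma\ge0$. Hence $\mu\ge k/12$. So, in a suitable frame at a general point of $\Gamma$, the coefficient of $z^\alpha$ vanishes to order at least $k/24$ whenever $\alpha_2+\alpha_3\le k/24$. These monomials make up at least $1/600$ of all monomials. Every $r\times r$ minor therefore vanishes to order at least $ckr$.

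By semistability, $s$ vanishes to order at most $mr/\delta<ckr$ along any surface. So the bad curves lie in a closed set of dimension at most one.
\end{proof}

On a general very ample surface $S$, therefore, $\Omega\langle t_0\omega\rangle$ is nef, and so is its second exterior power $T\langle2t_0\omega\rangle$. In particular $0\le c_2(Y)\cdot\omega\le C$.

Below we reduce $Y$ modulo a prime $p$ that is large in terms of $Y$ and the sheaves considered. The following properties persist: $\Omega$ is semistable; $\Omega\langle C\omega\rangle$ and $T\langle C\omega\rangle$ are ample on a general $S$; and $H$ generates the numerical classes of divisors. Rational curves of degree less than $2/t_0$ are bad. They have bounded degree, so they too remain finite in number.

\begin{stmt}{Lemma (5.5)}
\begin{enumerate}
\item On $Y$ or on its reduction, let $B\equiv b\omega$ be a prime divisor with multiplicities $\nu_j$ along distinct curves of degrees $\ell_j$. If $\ell=\sum\ell_j\le\delta^2$, then $\sum\nu_j\ell_j\le C\sqrt\ell\,b$.
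\item If an effective $\Q$-divisor $D\equiv\omega$ has multiplicity at least $\gamma\ge2/\delta$ along a curve $\Gamma$, then $\omega\cdot\Gamma\le C/\gamma^2$.
\item Bad curves have degree at most $C$.
\end{enumerate}
\end{stmt}

\begin{proof}
On a resolution $\tilde B$ of $B$, adjunction gives
$$K_{\tilde B}\cdot\omega\le b^2\omega^3-\sum\nu_j(\nu_j-1)\ell_j .$$
If the left side is negative, then $B$ is covered by rational curves of degree at most $4b\omega^3/(-K_{\tilde B}\cdot\omega)$, by [MM]. This degree is at least $2/t_0$. Hence $\sum\nu_j(\nu_j-1)\ell_j\le Cb^2$, with no condition on $\ell$. Now (1) follows by Cauchy--Schwarz. For (2), some component of $D$ has $\nu\ge\gamma b\ge2$.

For (3), factor the section of (5.4) as $s=s_Bs'$, where $s'$ has no divisorial zeros. If $s_B$ accounts for half of the multiplicity along $\Gamma$, we apply (2). Otherwise restrict to a general $S$. The ideal of $s'$, twisted by $Ckr\omega$, is a quotient of a nef bundle. It has finite cosupport and order at least $ckr$ at the points of $\Gamma\cap S$. Its self-intersection is non-negative, so $c^2\omega\cdot\Gamma\le C$.
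\end{proof}

In (5.6)--(5.8), $\fa$ is the ideal of a reduced curve of degree $\ell\le\delta^2$, and $n\ge1$.

\begin{stmt}{Lemma (5.6)}
Let $\cE$ be $\cO$, $\Omega$ or $T$. Put $\tau=0$ in the first case and $\tau=1$ otherwise. Let $\fa^n\cE\subset\cK\subset\cE$. Reduce modulo a large $p$, and let $\Fr$ be the Frobenius map of exponent $q=p^e$, $e\ge0$. Put $\kappa=(\tau+n\sqrt\ell)q$. Then $H^2((\Fr^*\cK)(m))=0$ for $m\ge C\kappa$.
\end{stmt}

\begin{proof}
Let $\cV=(\Fr^*\cK)(m)$, of rank $r$. We measure slopes in multiples of $\omega$; those of $\cV$ lie within $C\kappa$ of $m$. If the lemma fails, Serre duality gives a non-split extension
$$0\to\cO\to\cG\to\cV\to0 .$$
It stays non-split under further Frobenius pull-backs, because the pull-backs of $\cV$ have no non-zero maps to $\Omega$. So we may assume that the Harder--Narasimhan factors of $\cG$ are strongly semistable, and then they satisfy Bogomolov's inequality [La, Theorems 2.7 and 3.2].

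Their ranks $r_i$ and slopes $\mu_i$ satisfy
$$0\le\mu_i\le m+C\kappa,\qquad\sum r_i\mu_i=rm,\qquad\sum r_i\mu_i^2\ge rm^2-C\kappa^2 .$$
Hence each $\mu_i$ is within $C\kappa$ of $0$ or of $m$. If $m/\kappa$ is large, the last factor has rank one and slope at most $C\kappa$. It receives no non-zero map from $\cV$. So the extension has a rational retraction $\cG\to\cO(B)$, with $B\equiv b\omega$ effective and $b\le C\kappa$.

Restrict to a general $S$, and blow up the points of $V(\fa)\cap S$. Let $E$ be the exceptional divisor. Near such a point, $\cV|_S$ contains $\mathfrak m^{2nq}(\Fr^*\cE)(m)$. By duality for the blow-up, we obtain an extension of
$$\cV'=(\Fr^*\cE)(m)\big(-(2nq+1)E\big)$$
by $\cO$ that agrees with the given one outside $E$. Let $B'$ be the polar divisor of its retraction.

For each component $\Gamma$ of $B'$ there is a non-zero map $\cV'|_\Gamma\to\cO_\Gamma(B')$. By nefness and (5.5)(1), this gives $B'\cdot\Gamma\ge(m-C\kappa)\,\omega\cdot\Gamma$. Summing, and using the Hodge index theorem, we get
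$$(m-C\kappa)\,\omega\cdot B'\le B'^2\le b\,\omega\cdot B' .$$
So $\omega\cdot B'=0$. Thus the retraction has no poles on $Y$, a contradiction.
\end{proof}

\begin{stmt}{Corollary (5.7)}
\begin{enumerate}
\item If $Z\subset V(\fa^n)$, then $\chi(\cO_Z)\ge-C(n^2\ell)^{3/2}$.
\item If $n^2\ell\le1$, every quotient $Q$ of $\Omega/\fa^n\Omega$ or of $T/\fa^nT$ has $\chi(Q)\ge-C$.
\end{enumerate}
\end{stmt}

\begin{proof}
Write $Q=\cE/\cK$. Its degree is at most $3n^2\ell$. Since $K_Y=0$,
$$\chi((\Fr^*Q)(m))=q^3\chi(Q)+q^2m\deg Q .$$
Take $m\approx C\kappa$ and let $q\to\infty$. By (5.6),
$$\chi((\Fr^*Q)(m))\ge\chi((\Fr^*\cE)(m))-h^0((\Fr^*\cE)(m)).$$
For $\cE=\cO$ the right side is zero, which gives (1).

In the other cases $h^0\le Cq^3+O(q^2)$, by restriction to curves as in (5.1). So Riemann--Roch gives $\chi(Q)\ge\operatorname{ch}_3(\cE)-C$. Taking $Q=0$ for both $\Omega$ and $T$ shows that $|\operatorname{ch}_3(\cE)|\le C$. This gives (2).
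\end{proof}

\begin{stmt}{Lemma (5.8)}
If $n^2\ell\le c$, then $H^1(\cO/\fa^n)=0$.
\end{stmt}

\begin{proof}
Suppose not. Then the dualizing sheaf of $V(\fa^n)$ has a non-zero section. Its annihilator defines a Cohen--Macaulay curve $Z$, and $\cO_Z$ embeds in the dualizing sheaf of $Z$ with cokernel of length $-2\chi(\cO_Z)$. By (5.7)(1) this cokernel is zero. Serre's construction gives a vector bundle
$$0\to\cO\to\cE\to I_Z\to0 .$$
Over $U=Y\setminus Z$ this extension is a non-trivial $\mathbf G_a$-torsor $\mathcal T$. Let $P=(\mathcal T\times\mathcal T)/\mathbf G_a$. It is a non-trivial torsor over $U\times U$, with local fibre coordinate $t$, and it has a canonical section $U_0$ over the diagonal. We choose absolute constants $1\ll\Lambda\ll\lambda$, and then take $c$ small in terms of $\lambda$.

\smallskip
\emph{Step 1: many functions on $P$.} Put $k=\lambda m$. The bundle $S^k\cE$ is filtered by the sheaves $I_Z^j$, $j\le k$. By (5.6) with $q=1$ and semicontinuity, $H^2(I_Z^j(m))=0$. So Riemann--Roch gives $\dim A\ge ckm^3$ for $A=H^0(S^k\cE(m))$.

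The elements of $A$ are $\cO(m)$-valued functions on $\mathcal T$ of fibre degree at most $k$. The generator $\partial$ of $\mathbf G_a$ acts on $A$ with $\partial^{k+1}=0$, and its kernel is $H^0(\cO(m))$. So it has at least $cm^3$ Jordan blocks of length at least $ck$. Hence $(A\otimes A)^{\mathbf G_a}$ has dimension at least $c\lambda m^7$.

These invariants form a graded linear series on $P$. By Fujita approximation [KK], its moving part $M$, on a smooth projective model, has $M^7\ge c\lambda m^7$ for a large $m$, which we now fix. Put $V_j=H^0(jM)$. Its elements are sections of $\cO(jm)\boxtimes\cO(jm)$ on $P$ of degree at most $j\lambda m$ in $t$. The space $V_j$ is invariant under $\mathbf G_a$ and under the exchange of the factors. Filtering it by the degree in $t$ shows that $M$ has degree at least $c\lambda m$ on a general fibre.

\smallskip
\emph{Step 2: an element of $V_j$ has multiplicity at most $C\sqrt\lambda\,jm$ at a very general point.} Let $g$ be an irreducible factor, of fibre degree $e$, class $b_1\omega_1+b_2\omega_2$ and multiplicity $\mu$. Put $b=b_1+b_2$. If $e=0$, then $\mu\le Cb$ by (5.3).

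Let $e>0$. Then $b\ge1$, since otherwise $g$ would be monic and the mean of its roots would trivialize $P$. The resultant of $g$ and $\partial_tg$ has multiplicity at least $\mu(\mu-1)$ at the image point. So $\mu^2\le Ceb$ by (5.3). Now sum over the factors and apply Cauchy--Schwarz.

\smallskip
\emph{Step 3: the Seshadri constant of $M$ at a very general point $x$ is at least $\Lambda m$.} Suppose not, and take a curve $\Gamma$ with $M\cdot\Gamma<\Lambda m\mult_x\Gamma$. It is not a fibre, by Step 1.

We claim that there is a non-vertical vector $v$ at $x$ in whose direction all leading forms of $V_j$ have degree at most $2\Lambda jm$. This follows from (5.3.1) if such a curve has a non-vertical tangent at $x$. Otherwise the corresponding curves at very general points of $\Gamma$ differ from $\Gamma$. They sweep out a set of dimension at least two whose closure contains $x$. Its tangent cone contains a non-vertical vector, and we apply (5.3.1) twice.

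The filtration of $V_j\otimes\cO_P$ by the order of vanishing is $\mathbf G_a$-equivariant. So it descends to a filtration of a bundle on $U\times U$ with trivial determinant. Refine it by the degree of the leading form in $dt$. The graded pieces are twists of subsheaves of symmetric powers of $\Omega_{Y\times Y}$. Choosing $t$ with $dt(v)=0$, we see that (5.2) applies to them with the projection of $v$.

Hence half of the total rank lies in symmetric powers of degree at most $C\Lambda jm$. By Step 2, the degree in $dt$ is at most $C\sqrt\lambda\,jm$. So
$$\dim V_j\le C\Lambda^6\sqrt\lambda\,(jm)^7 .$$
For $\lambda\gg\Lambda^{12}$ this contradicts $M^7\ge c\lambda m^7$.

\smallskip
\emph{Step 4: the diagonal.} For large $j$, the space $V_j$ generates jets of order $k'=\lfloor\Lambda jm/2\rfloor$ at a general point. Put $N=\binom{k'+7}7$. Form the Wronskians of $N$-tuples in $V_j$, using the invariant volume form of $P$.

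The conormal bundle of $U_0$ is an extension of $\cO$ by $\Omega$. By (5.1.1), vanishing to order $J$ along $U_0$ imposes at most $CJ^4(jm)^3$ conditions on $V_j$. This is at most $N/2$ for $J=c\Lambda^{7/4}jm$. So every Wronskian vanishes along $U_0$ to order at least $N(J/2-k')$.

The Wronskians span a non-zero representation of $\mathbf G_a$, which contains a non-zero invariant. This invariant is a section of $\cO(jmN)\boxtimes\cO(jmN)$ on $Y\times Y$, with multiplicity at least $N(J/2-k')$ along the diagonal. By (5.3), $c\Lambda^{7/4}-\Lambda\le C$. This is false for large $\Lambda$.
\end{proof}

\para{5.9} We can now prove (1.9). If it is false, there are threefolds $Y_i$ over $\Qb$ with $d(Y_i)\to\infty$ such that $Y_i$ is not $(1/i)$-regular. Fix a non-principal ultrafilter. Limits, and statements about almost all $i$, refer to it. From now on constants may depend on the sequence, but not on $i$, and we omit the index.

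Call a sequence of irreducible curves \emph{small} if the degrees tend to zero. By (5.8), small curves are smooth and rational, and the summands of their conormal bundles have degrees between $-1$ and $3$. For $n$ distinct small curves, the image of $\Omega$ in the sum of their canonical bundles has $\chi\le-n$. So by (5.7)(2) there are only finitely many small curves. Let $\Sigma$ be their union, and $\fa$ its ideal. Then all other curves have degree at least some $\ell_0>0$, since otherwise we could select one more small curve.

For fixed $n$, the schemes $V(\fa^n)$ form a bounded family. Indeed, a line bundle of degree one on each component gives a finite map to $\PP^1$. The direct image of $\cO$ under this map has bounded rank, bounded $h^0$, and $h^1=0$. So the ultraproducts of the $V(\fa^n)$ are projective schemes over the ultrapower $\K$ of $\Qb$. Together they form a smooth formal threefold $\fY$ with trivial canonical bundle, and $H^1(\cO_\fY)=0$.

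Let $\mathcal F$ be $\Omega/\fa^n\Omega$ or $T/\fa^nT$. Let $Q$ be its quotient by the subsheaf generated by global sections. That subsheaf has $H^1=0$, so $H^0(Q)=0$ and $h^1(\mathcal F)=-\chi(Q)$. By (5.7)(2) this is bounded independently of $n$. Hence (1.10) applies to each connected component of $\fY$.

A small resolution of an isolated singularity is dominated by the blow-up of an ideal supported at the singular point. Principalize this ideal on the resolution, by blow-ups with smooth centres over the closed fibre. The result carries an effective divisor $F$ such that $-F$ is ample over the singularity, and the support of $F$ is the whole closed fibre. These data involve only a finite thickening, so they transfer to almost all $Y_i$. We obtain $Y'\to Y$ and $F$, with support the preimage of $\Sigma$, such that:
\begin{enumerate}
\item[(a)] the coefficients of $F$ are bounded, so that $K_{Y'/Y}\ge cF$;
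\item[(b)] a fixed multiple of $-F$ is very ample on the support of $F$.
\end{enumerate}
If $\Sigma$ is empty, we take $Y'=Y$ and $F=0$.

Let $\Gamma\not\subset\Sigma$ be a curve, and let $W$ be a point of $Y$ or a component of $\Sigma$. Write $I_W\cdot\Gamma$ for the degree of the divisor that $I_W$ defines on the normalization of $\Gamma$. We claim that
\begin{equation}\tag{5.9.1}
I_W\cdot\Gamma\le C\,\omega\cdot\Gamma .
\end{equation}

Counting conditions, we find a section of $\cO(m)$ that vanishes to order $k=cm$ along $W$. Suppose first that the degree of $\Gamma$ exceeds a large constant. By (5.5), $\Gamma$ is not bad, and the section has multiplicity $\mu\le k/2$ along $\Gamma$. Its leading form is a non-zero section of $S^\mu\Omega(m)$ on the normalization, and it vanishes on $I_W^{k-\mu}$. Hence
$$(k-\mu)\,I_W\cdot\Gamma\le(m+2t_0\mu)\,\omega\cdot\Gamma,$$
which gives (5.9.1). Suppose next that the degree of $\Gamma$ is bounded. The number $I_W\cdot\Gamma$ is at most the length of $W\cap\Gamma$ plus the delta invariant of $\Gamma$. Both are bounded, by (5.7)(1) applied to $\Gamma$ or to $\Gamma\cup W$. As $\omega\cdot\Gamma\ge\ell_0$, we again get (5.9.1).

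Let $\Gamma'$ be the strict transform of $\Gamma$. By (5.9.1) and (a), both $F\cdot\Gamma'$ and the multiplicities of $\Gamma'$ are at most $C\,\omega\cdot\Gamma$. For a curve $\Gamma'$ inside the support of $F$, (b) gives $-F\cdot\Gamma'\ge c\mult_x\Gamma'$. Now replace $F$ by a small fixed multiple. Then, for a constant $\theta>0$, we have $K_{Y'/Y}\ge\theta F$ and
$$(\omega-aF)\cdot\Gamma'\ge\theta a\mult_x\Gamma'$$
for all curves $\Gamma'\subset Y'$, all points $x$ and all $0<a\le1$. So almost all $Y_i$ are $\theta$-regular, a contradiction. This proves (1.9), and with it (1.6) and (1.5). \qed

\end{document}
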